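\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathcal{R}^{*}}
\newcommand{\E}{\mathcal{E}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\Tr}{Tr}

\title{Mixed Norm Restriction Estimates for the 3-d Paraboloid\\ over Finite Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\F$ be a finite field in which $-1$ is not a square. We show that the extension operator of the 3-d paraboloid maps $L^2$ to $L^s_tL^r_x$, uniformly in $\F$, whenever $1/s+2/r\le 1$ and $s>7/3$. The restriction conjecture of Mockenhaupt and Tao for this surface is the case $s=r=3$. In fields of prime order we obtain every pair allowed by the necessary conditions except $(s,r)=(2,4)$. The main tool is the Hodge index theorem.
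\end{abstract}

\section{Introduction}

Restriction theory asks how large the $L^r$ norm of a function can be when its Fourier transform lives on a curved hypersurface. Mockenhaupt and Tao \cite{MT} posed the question over a finite field $\F$, of order $q$ and odd characteristic $p$. Fix a nontrivial additive character $e$, and give the paraboloid $\mathcal P=\{(\xi,\xi\cdot\xi):\xi\in\F^2\}$ its uniform probability measure $d\sigma$. The extension of $f:\mathcal P\to\mathbb C$ is
\[
(fd\sigma)^\vee(\underline x,t)=q^{-2}\sum_{\xi\in\F^2}f(\xi)\,e(\underline x\cdot\xi+t\,\xi\cdot\xi),\qquad (\underline x,t)\in\F^2\times\F .
\]
Let $\R(2\to r)$ be the norm of this operator from $L^2(\mathcal P,d\sigma)$ to $L^r(\F^3)$ with counting measure. Constants implied by $\ll$ may depend on the exponents, but never on the field.

We assume throughout that $-1$ is not a square. Mockenhaupt and Tao conjectured that $\R(2\to3)\ll1$ in this case, and proved $\R(2\to r)\ll1$ for $r>18/5$. The endpoint $18/5$ appears in \cite{LL}, and Lewko \cite{L13} reached $18/5-\delta$ for some $\delta>0$. For general $\F$ the best range we know of in the literature is $r>32/9$ \cite{LB1}. For prime fields, improvements in \cite{SdZ,RS,L20,LB2} were followed by the range $r>10/3$, which Lewko \cite{LST} deduced from a sharp Szemer\'edi--Trotter theorem; see also Miao and Xie \cite{MX}.

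The function $(fd\sigma)^\vee$ is the analogue of a solution of the Schr\"odinger equation, with $t$ as time. As with Strichartz estimates \cite{KT}, it is natural to measure time and space separately. Let $\R(2\to s,r)$ be the best constant in
\[
\Big(\sum_{t\in\F}\Big(\sum_{\underline x\in\F^2}|(fd\sigma)^\vee(\underline x,t)|^r\Big)^{s/r}\Big)^{1/s}\le \R(2\to s,r)\,\|f\|_{L^2(\mathcal P,d\sigma)} .
\]
Testing on the indicators of a point and of the circle $\xi\cdot\xi=1$ shows that a uniform bound requires
\begin{equation}\label{eq:nec}
\frac1s+\frac2r\le1\qquad\text{and}\qquad s\ge2 .
\end{equation}
The critical line runs from $(\infty,2)$, which is Plancherel's identity, through the conjecture at $(3,3)$, to $(2,4)$. By H\"older's inequality the estimates become stronger as $s$ decreases along it. Our main result goes past the conjectured point.

\begin{theorem}\label{thm:general}
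Let $\F$ be a finite field in which $-1$ is not a square. If $1/s+2/r\le1$ and $s>7/3$, then $\R(2\to s,r)\ll1$. In particular $\R(2\to3)\ll1$.
\end{theorem}

On the critical line this allows every $r<7/2$. When there are no subfields we can go further.

\begin{theorem}\label{thm:prime}
Let $\F$ be a field of prime order in which $-1$ is not a square. Then $\R(2\to s,r)\ll1$ for all $(s,r)\neq(2,4)$ satisfying \eqref{eq:nec}, and $\R(2\to2,4)\ll(\log q)^{1/2}$.
\end{theorem}

We do not know whether the logarithm can be removed. We expect the range in Theorem \ref{thm:prime} to hold in all finite fields with $-1$ not a square, but we do not prove it there for $2\le s\le7/3$.

The proof does not use incidence estimates. We express the values of $(fd\sigma)^\vee$ as intersection numbers of a real divisor with lines on a Hermitian surface. A polynomial vanishing on some of these lines then gives, through the Hodge index theorem, a weighted $L^2$ estimate whose constant is a degree of the polynomial. There is an error term when a certain Artin--Schreier cover splits. In prime fields this cannot happen for the degrees we use, and controlling it is the additional work in Theorem \ref{thm:general}.

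The use of the Hodge index theorem for such purposes goes back to Weil, Mattuck--Tate and Grothendieck; see \cite{Gro}. We choose our polynomial by counting parameters, as in Dvir \cite{Dvir}, with multiplicities as in \cite{DKSS}. The closest earlier construction is that of Lewko \cite{LST}, who lowers the degree of a polynomial vanishing on a family of lines by adding the slope as a variable. We use two slope variables, which are tied together by the Frobenius map.

\section{Weights and polynomials}

Changing $e$ only dilates $(\underline x,t)$, so we take $e(c)=\exp(2\pi\sqrt{-1}\,\Tr(c)/p)$, where $\Tr$ is the trace to $\F_p$. Let $k$ be an algebraic closure of $\F$. Identify $\F^2$ with $\F(i)=\F_{q^2}$, where $i^2=-1$, and write $\bar\xi=\xi^q$. For $v=(x_1,x_2,t)\in\F^3$ put $y_v=(x_1+ix_2)/2$ and $t_v=t$. We write $u=(fd\sigma)^\vee$, and use $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for $L^2(d\sigma)$. Then
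\[
u(v)=\langle f,\chi_v\rangle,\qquad \chi_v(\xi)=e(-\xi\bar y_v-\bar\xi y_v-\xi\bar\xi t_v).
\]
Plancherel's identity and the evaluation of Gauss sums give
\begin{equation}\label{eq:basic}
\sum_{v:\,t_v=t}|u(v)|^2=\|f\|^2,\qquad |\langle\chi_v,\chi_{v'}\rangle|\le q^{-1}\quad(v\ne v').
\end{equation}
For a weight $w:\F^3\to[0,\infty)$, let $\Lambda(w)$ be the best constant in
\[
\sum_v w(v)|u(v)|^2\le\Lambda(w)\|f\|^2,
\]
and put $\Lambda(E)=\Lambda(1_E)$. This quantity is monotone and subadditive, and $\Lambda(E)\le q$.

A nonzero $S\in k[\zeta,\omega,x,t]$ has \emph{bidegree} $(d,\delta)$ if its total degrees in $(\zeta,\omega)$ and in $(x,t)$ are $d$ and $\delta$. Let $\mu_S(v)$ be its order of vanishing along the line
\[
\omega=y_v+\zeta t_v,\qquad x=\bar y_v,\qquad t=t_v .
\]
Both the bidegree and $\mu_S$ are additive under products. If $S$ is irreducible and $\delta=0$, then $\mu_S$ is either zero or the indicator of one point.

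\begin{lemma}\label{lem:count}
Let $w$ be an integer valued weight, and let $d,D\ge0$ be integers with $(d+2)(D+1)^2>4\sum_vw(v)^3$. Then some nonzero $S$ of bidegree at most $(d,D)$ has $\mu_S\ge w$.
\end{lemma}

\begin{proof}
Expand $S$ in $\omega'=\omega-y_v-\zeta t_v$, $x'=x-\bar y_v$ and $t'=t-t_v$. The coefficients are polynomials in $\zeta$ of degree at most $d$, and at most $w(v)^3$ of them are required to vanish. This gives at most $(d+1)\sum w^3$ linear conditions on $\binom{d+2}2\binom{D+2}2$ unknowns.
\end{proof}

Call $S$ \emph{admissible} if it is irreducible with $d<q$ and $\delta\ge1$. For any $S$ put
\[
S^\flat(\zeta,\omega,t)=S(\zeta,\omega,\omega^q-\zeta^qt,t).
\]

\begin{lemma}\label{lem:flat}
Let $S$ be admissible.
\begin{itemize}
\item[(i)] $S^\flat$ is irreducible. If $T$ has degree less than $q$ in $(\zeta,\omega)$ and $S\nmid T$, then $S^\flat\nmid T^\flat$.
\item[(ii)] $S^\flat$ vanishes to order exactly $\mu_S(v)$ along the line $\omega=y_v+\zeta t_v$, $t=t_v$.
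\item[(iii)] $\sum_v\mu_S(v)(\mu_S(v)-1)\le4q\delta^2$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Homogenize $(\zeta,\omega)$ with a variable $a$, and $(x,t)$ with a variable $b$. Consider the bigraded domain
\[
R=k[a,\zeta,\omega,b,x,t]/(a^qx+\zeta^qt-\omega^qb).
\]
The element $a$ is prime and $R[1/a]$ is a localized polynomial ring, so $R$ is factorial by Nagata's criterion. Factors of bihomogeneous elements are bihomogeneous, and $R$ agrees with the polynomial ring when the first degree is less than $q$. Hence the homogenization of $S$ is prime in $R$, and it divides none of $a$, $b$ and the homogenization of $T$. Now dehomogenize.

(ii) In the coordinates of Lemma \ref{lem:count}, the substitution is $x'=\omega'^q-\zeta^qt'$. The lowest form of $S$ has coefficients of degree less than $q$ in $\zeta$, so it stays nonzero when we put $x'=-\zeta^qt'$.

(iii) Some first partial derivative $T$ of $S$ is nonzero, and $\mu_T\ge\mu_S-1$. By (i), $S^\flat$ and $T^\flat$ are coprime in $k(\zeta)[\omega,t]$. Their degrees are at most $2q\delta$ in $\omega$ and $\delta$ in $t$, and the points $(y_v+\zeta t_v,t_v)$ are distinct. Apply B\'ezout's theorem on $\mathbb P^1\times\mathbb P^1$.
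\end{proof}

For admissible $S$, let $K_S$ be the function field of the surface $S^\flat=0$. We say that $S$ is \emph{split} if
\[
\phi:=\zeta^q\omega-\zeta\omega^q
\]
equals $g^p-g$ for some $g\in K_S$.

\begin{lemma}\label{lem:pdiv}
If $S$ is split, then $p$ divides $\delta$.
\end{lemma}

\begin{proof}
Since $d<q$, the degree of $S^\flat$ in $t$ is exactly $\delta$, so $[K_S:k(\zeta,\omega)]=\delta$. The degree $q+1$ of $\phi$ is prime to $p$, so $g\notin k(\zeta,\omega)$. Thus $g$ generates a subextension of degree $p$.
\end{proof}

\section{The weighted $L^2$ estimate}

The purpose of this section is to prove the following.

\begin{proposition}\label{prop:hodge}
Let $S$ be admissible, of bidegree $(d,\delta)$. If $S$ is not split, then $\Lambda(\mu_S)\le3\delta$. In all cases, for every $E\subseteq\F^3$,
\[
\Lambda(\mu_S1_E)\le6\delta+\frac{16}{q\delta}\sum_{v\in E}\mu_S(v)^2 .
\]
\end{proposition}

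The Hodge index theorem \cite[V.1.9]{Har} says that the intersection form on real divisors of a smooth projective surface, modulo numerical equivalence, has exactly one positive direction. After resolving singularities it applies to Cartier divisors on any integral projective surface. So $\beta^2\le0$ if $\beta$ is orthogonal to an ample class. Also, for nef classes $H,L$ and any $\beta$,
\begin{equation}\label{eq:lorentz}
\beta^2\,(H\cdot L)\le2\,|\beta\cdot H|\,|\beta\cdot L| .
\end{equation}
To see this when $\beta^2>0$, write $H=a\beta+H'$ and $L=b\beta+L'$ with $H',L'\perp\beta$. Then $-H'^2\le a^2\beta^2$ and $-L'^2\le b^2\beta^2$, and Cauchy--Schwarz on $\beta^\perp$ gives $H\cdot L\le2|ab|\beta^2$.

Let $X\subset\mathbb P^3$ be the closure of $z^q-z=\phi(\zeta,\omega)$. This is a Hermitian surface. It is smooth of degree $q+1$, so each of its lines has self-intersection $1-q$. The group $\F$ acts on $X$ by translating $z$. For $\xi\in\F_{q^2}$, $v\in\F^3$ and $c\in\F$, the surface contains the projective lines
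\[
B_{\xi,c}:\ \zeta=\xi,\ z=c-\bar\xi\omega,\qquad\qquad
\ell_{v,c}:\ \omega=y_v+\zeta t_v,\ z=c+\zeta\bar y_v .
\]
Two lines $B_{\xi,c}$ and $B_{\xi',c'}$ meet exactly when $\xi=\xi'$. The line $\ell_{v,c}$ meets $B_{\xi,c'}$ exactly when $c'=c+\xi\bar y_v+\bar\xi y_v+\xi\bar\xi t_v$. Therefore the real divisor
\[
\alpha_f=q^{-2}\sum_{\xi,c}\Re\big(f(\xi)e(c)\big)B_{\xi,c}
\]
has degree zero and satisfies
\begin{equation}\label{eq:alpha}
\alpha_f^2=-\tfrac12\|f\|^2,\qquad \alpha_f\cdot\ell_{v,c}=\Re\big(e(c)u(v)\big).
\end{equation}
For $\rho\in\mathbb C$ with $|\rho|=1$ we also have the numerical equivalence
\begin{equation}\label{eq:numeq}
q\,\alpha_{\rho\chi_v}+\sum_c\Re\big(\rho e(c)\big)\ell_{v,c}\equiv0 .
\end{equation}
Indeed, the lines $\ell_{v,c}$ with $v$ fixed meet at infinity. So the left side has degree zero and square $-q^2/2+q^2-q^2/2=0$, and the Hodge index theorem applies.

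Let $V$ be the smooth threefold of pairs consisting of a point of $X$ and a tangent line at that point. It is a $\mathbb P^1$-bundle over $X$. Let $H$ and $L$ be the pullbacks of the hyperplane class of $\mathbb P^3$ and of the Pl\"ucker class of the Grassmannian. Both are globally generated, and $L$ has degree one on the fibres. We omit pullbacks from the notation.

Let $V^\circ$ be the open set where the point is affine and the line has a direction of the form $(1,t,x)$. Tangency means exactly that
\[
x=\omega^q-\zeta^qt .
\]
Thus $V^\circ$ is an \'etale cover of $(\zeta,\omega,t)$-space with group $\F$. Its complement consists of the preimages of the $q+1$ lines of $X$ at infinity, together with the closure of the section $d\zeta=0$. Each of these irreducible divisors is stable under $\F$.

A line $\ell\subset X$ lifts to the curve $C_\ell=\ell\times\{\ell\}$ in $V$. These curves are disjoint, with $H\cdot C_\ell=1$ and $L\cdot C_\ell=0$. The normal bundle $N$ of $C_\ell$ is an extension of $N_{\ell/X}$, of degree $1-q$, by $\operatorname{Hom}(T_\ell,N_{\ell/X})$, of degree $-1-q$. If an effective divisor $Z$ has multiplicity $m$ along $C_\ell$, its equation gives a nonzero section of $\operatorname{Sym}^mN^*\otimes\mathcal O(Z)$ on $C_\ell$. Hence
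\begin{equation}\label{eq:neg}
Z\cdot C_\ell\ge-(q+1)m .
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:hodge}]
Write $\mu=\mu_S$. We may assume that $\mu\ge1$ on $E$, and we put $Q(f)=\sum_{v\in E}\mu(v)|u(v)|^2$. Since $t$ and $x$ are ratios of Pl\"ucker coordinates, $S$ defines an effective divisor $D_S\sim dH+\delta L$ on $V$. By Lemma \ref{lem:flat}, its components that meet $V^\circ$ form one $\F$-orbit $Z_1,\dots,Z_J$, and each occurs once. Its multiplicity along $C_{\ell_{v,c}}$ is $\mu(v)$.

Blow up the curves $C_\ell$ for $\ell=\ell_{v,c}$ with $v\in E$ and $c\in\F$. Denote the exceptional divisors by $\E_\ell$ and strict transforms by a tilde. For classes $A,A'$ on $V$, the usual blow-up formulas read
\[
A\cdot A'\cdot\E_\ell=0,\qquad A\cdot\E_\ell^2=-A\cdot C_\ell,\qquad \E_\ell^3=-\deg N=2q .
\]
Put $a_\ell=\alpha_f\cdot\ell$ and $\beta=\alpha_f+(3q)^{-1}\sum_\ell a_\ell\E_\ell$. By \eqref{eq:alpha} and $d<q$,
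\begin{equation}\label{eq:square}
\beta^2\cdot\widetilde D_S=-\frac\delta2\|f\|^2+\sum_{v\in E}\sum_{c} a_{\ell_{v,c}}^2\Big(\frac{2\mu(v)}{3q}-\frac{d+2q\mu(v)}{9q^2}\Big)\ge\frac16Q(f)-\frac\delta2\|f\|^2 .
\end{equation}

Translation by $c$ acts on $\beta$ by replacing $f$ with $e(-c)f$. Suppose that $e$ is nontrivial on the stabilizer of a component $Z$ of $D_S$. Averaging over the stabilizer shows that $\beta|_{\widetilde Z}$ is orthogonal to an $\F$-invariant ample class, so $\beta^2\cdot\widetilde Z\le0$. This applies to all components outside $V^\circ$. If $e$ is trivial on the stabilizer of $Z_1$, then $g=z+z^p+\dots+z^{q/p}$ is invariant under that stabilizer. It then lies in $K_S$ and satisfies $g^p-g=\phi$. So if $S$ is not split, the left side of \eqref{eq:square} is at most zero. This proves the first claim.

For the second claim we apply \eqref{eq:lorentz} on each $\widetilde Z_j$. Write $Z_1\sim\delta_1L+\gamma$ with $\gamma$ a class on $X$, and define $f_0$ by
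\[
\alpha_f\cdot\gamma=J^{-1}\Re\langle f,f_0\rangle\qquad\text{for all }f.
\]
Averaging over $\F$ gives $\alpha_f\cdot L^2=\alpha_f\cdot H\cdot L=0$. For fixed $v$ and $j$, the multiplicities of $Z_j$ along the curves $C_{\ell_{v,c}}$ add up to $q\mu(v)/J$. It follows that
\[
|\beta\cdot L\cdot\widetilde Z_j|\le\frac{|\langle f,f_0\rangle|}J,\qquad
|\beta\cdot H\cdot\widetilde Z_j|\le\frac1{3J}\sum_{v\in E}\mu(v)|u(v)| .
\]
Moreover $H\cdot L\cdot Z_j\ge q^2\delta/J$. To see this, cut by $\zeta=c_1$ and $x+c_2t=c_3$, with general $c_1,c_2,c_3\in k$. In $(\zeta,\omega,t)$-space this is a curve parametrized by $\omega$, on which $t$ has degree $q$. As $d<q$, the restriction of $S^\flat$ has degree at least $q\delta$. So $\sum Z_j$ meets the two divisors in at least $q^2\delta$ isolated points, counted with multiplicity. For globally generated classes such a count is at most the intersection number \cite[Theorem 12.2]{Ful}. From \eqref{eq:lorentz} and \eqref{eq:square} we now obtain
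\begin{equation}\label{eq:rankone}
Q(f)\le3\delta\|f\|^2+\frac4{q^2\delta}|\langle f,f_0\rangle|\sum_{v\in E}\mu(v)|u(v)| .
\end{equation}

Let $\ell=\ell_{v,c}$ with $v\in E$. The components of $D_S$ outside $V^\circ$ do not contain $C_\ell$, so $\sum_jZ_j\cdot C_\ell\le d$. With \eqref{eq:neg} this gives $\sum_j|Z_j\cdot C_\ell|\le d+2(q+1)\mu(v)\le4q\mu(v)$. Since $\gamma\cdot\ell=Z_1\cdot C_\ell$, we get $\sum_c|\gamma\cdot\ell_{v,c}|\le4q^2\mu(v)/J$. Intersecting \eqref{eq:numeq} with $\gamma$ then yields
\[
|\langle f_0,\chi_v\rangle|\le4q\mu(v).
\]
By \eqref{eq:rankone}, the form $Q$ has norm at most $3\delta$ on $f_0^\perp$, and at most $3\delta+16(q\delta)^{-1}\sum_E\mu^2$ on the span of $f_0$. As $Q$ is positive semidefinite, its norm is at most the sum of these two numbers.
\end{proof}

Together with Lemma \ref{lem:flat}(iii), this gives:

\begin{corollary}\label{cor:simple}
If $S$ is admissible and $E\subseteq\F^3$, then
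\[
\Lambda(\mu_S1_E)\ll\delta+\frac{|\{v\in E:\mu_S(v)=1\}|}{q\delta}.
\]
\end{corollary}

\section{Reduction to level sets}

Let $\|f\|=1$ and $0<\nu\le1$. Suppose that for each $t$ in some subset of $\F$ we have a set $E_t\subseteq\F^2\times\{t\}$ with
\begin{equation}\label{eq:mass}
\nu\le\sum_{v\in E_t}|u(v)|^2\le2\nu,\qquad\text{and put}\qquad A=\sum_t|E_t|^{-1/2}.
\end{equation}
We write $\mathcal C(\alpha)$ for the claim that $A\ll\nu^{-\alpha}$ always holds. An $L^3$ estimate gives $\mathcal C(3/2)$ by H\"older's inequality. We will prove $\mathcal C(1)$ for prime fields and $\mathcal C(7/6)$ in general.

\begin{lemma}\label{lem:level}
Assume $\mathcal C(\alpha)$, where $1\le\alpha<3/2$. Then $\R(2\to s,r)\ll1$ whenever $1/s+2/r\le1$ and $s>2\alpha$.
\end{lemma}

\begin{proof}
Since $\ell^r$ norms decrease in $r$, we may assume $1/s+2/r=1$. The case $s>3$ follows from $s=3$ by H\"older's inequality and \eqref{eq:basic}, so let $s\le3\le r$ and $\|f\|=1$. Let $m_{t,j}$ be the size of the set $\{v:t_v=t,\ 2^{-j-1}<|u(v)|^2\le2^{-j}\}$, and let $\nu_{t,j}$ be the sum of $|u|^2$ over it. We omit empty sets. As $s/r\le1$ and $s/r-s/2=-1/2$,
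\[
\sum_t\|u(\cdot,t)\|_r^s\ll\sum_{t,j}\nu_{t,j}^{s/2}\,m_{t,j}^{-1/2}.
\]
Fix a dyadic $\nu\le1$ and keep the terms with $\nu\le\nu_{t,j}<2\nu$. For these, $m_{t,j}$ is comparable to $2^j\nu$. So for each $t$ the sum over $j$ is comparable to its first term, and by $\mathcal C(\alpha)$ the total is $O(\nu^{s/2-\alpha})$. This is summable over $\nu$.
\end{proof}

Next we attach polynomials to the sets $E_t$.

\begin{lemma}\label{lem:choose}
Assume \eqref{eq:mass}. Let $0<\kappa\le1/200$ and suppose that $A\ge6\kappa^{-3/2}$. Then there are irreducible polynomials $S_j$, of bidegrees $(d_j,\delta_j)$, and integer valued weights $w_j\le\mu_{S_j}$ supported on $\bigcup E_t$, such that
\[
\sum_j(d_j+\delta_j)\le2\kappa q,\qquad \sum_j\delta_j\le\frac{6q}{A\kappa^{1/2}},\qquad \sum_{j,v}w_j(v)\le\frac{8q^3}{A^2},
\]
and
\[
\nu q\le\sum_{j,v}w_j(v)|u(v)|^2 .
\]
\end{lemma}

\begin{proof}
Let $w$ take the value $b_t=\lfloor2qA^{-1}|E_t|^{-1/2}\rfloor$ on $E_t$, and vanish elsewhere. Then $q\le\sum b_t\le2q$. Hence $\sum w|u|^2\ge\nu q$ and $\sum w\le\sum w^3\le8q^3/A^2$. Apply Lemma \ref{lem:count} with $d=\lfloor\kappa q\rfloor$ and $D=\lfloor6q/(A\kappa^{1/2})\rfloor\le\kappa q$. Let the $S_j$ be the irreducible factors of the resulting polynomial, with repetition. Since $w\le\sum\mu_{S_j}$, we can write $w=\sum w_j$ as required.
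\end{proof}

\section{Proof of Theorem \ref{thm:prime}}

Let $q=p$. By Lemma \ref{lem:pdiv}, no admissible polynomial with $\delta<q$ is split.

We first prove $\mathcal C(1)$. Take $\kappa=1/200$. We may assume $A\ge6\kappa^{-3/2}$ and apply Lemma \ref{lem:choose}. A factor with $\delta_j\ge1$ contributes at most $3\delta_j$ to $\sum w_j|u|^2$, by Proposition \ref{prop:hodge}. A factor with $\delta_j=0$ contributes at most $2\nu$, and there are at most $2\kappa q$ of these. Thus
\[
\nu q\le4\kappa\nu q+\frac{18q}{A\kappa^{1/2}},
\]
and $A\ll\nu^{-1}$. Lemma \ref{lem:level} now gives the theorem for $s>2$.

For $s=2$, let $E\subseteq\F^3$ have at most $m$ points at each time. We claim that $\Lambda(E)\ll m^{1/2}$. This is trivial if $2m^{1/2}\ge q$. Otherwise apply Lemma \ref{lem:count} to $1_E$, with $d=q-1$ and $D=\lfloor2m^{1/2}\rfloor$. The factors with $\delta\ge1$ contribute at most $3D$ to $\Lambda(E)$. The others account for fewer than $q$ points. These contribute at most $2$, by \eqref{eq:basic} and Schur's test applied to the Gram matrix of the $\chi_v$. This proves the claim.

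Let $\nu_t(m)$ be the sum of the $m$ largest values of $|u(\cdot,t)|^2$. The claim says that $\sum_t\nu_t(m)\ll m^{1/2}\|f\|^2$. The values ranked from $m$ to $2m-1$ are at most $\nu_t(m)/m$. Summing over dyadic $m\le q^2$, we find
\[
\sum_t\|u(\cdot,t)\|_r^2\le\sum_m m^{2/r-1}\sum_t\nu_t(m)\ll\|f\|^2\sum_m m^{2/r-1/2}.
\]
The last sum is $O(1)$ for $r>4$ and $O(\log q)$ for $r=4$. \qed

\section{General finite fields with $-1$ not a square}

In general fields, split polynomials of small degree do occur, and the bound $\Lambda(\mu_S)\ll\delta$ can fail for them. We will show that, apart from a few times, their zeros are confined to curves of low degree.

Put $y=\omega-\zeta t$, so that $k[\zeta,\omega,x,t]=k[x,y,t][\zeta]$. Let $F_S(x,y,t)$ be the leading coefficient of $S$ as a polynomial in $\zeta$ over $k[x,y,t]$. It vanishes at $(\bar y_v,y_v,t_v)$ whenever $\mu_S(v)\ge1$. With $n=d+\delta$ we have
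\begin{equation}\label{eq:top}
\deg_{x,y}F_S\le\delta,\qquad\deg_tF_S\le n .
\end{equation}
Indeed, substituting $t=(\omega-y)/\zeta$ gives $\zeta^\delta S=\sum_{a+b\le\delta}c_{ab}(\zeta,\omega)x^ay^b$ with $\deg c_{ab}\le n$. To obtain $F_S$, keep the $c_{ab}$ of largest degree and evaluate their top forms at $(1,t)$.

The following structure theorem is proved in the appendix.

\begin{theorem}\label{thm:split}
Let $S$ be admissible and split, with $n=d+\delta\le q/100$.
\begin{itemize}
\item[(i)] $S\in k[\zeta,\omega,x^{q_1},t]$ for some power $q_1$ of $p$ with $q_1\ge q/(200n)$.
\item[(ii)] If $S\notin k[x,y,t]$, then $\deg_xF_S\le48n\delta/q$.
\end{itemize}
\end{theorem}

We will use it through the next lemma. The point is that conjugation exchanges $x$ and $y$, because $-1$ is not a square.

\begin{lemma}\label{lem:conj}
Let $0\ne G\in k[x^{q_1},y]$, where $q_1$ is a power of $p$. There is a nonzero polynomial $G_0$, of degree at most $2\deg_xG/q_1$, which vanishes at all but at most $(\deg G)^2$ of the zeros of $G$ of the form $(\bar y,y)$ with $y\in\F_{q^2}$.
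\end{lemma}

\begin{proof}
For an irreducible factor $P$ of $G$, form $\bar P$ by raising the coefficients to the power $q$ and exchanging $x$ and $y$. Each zero $(\bar y,y)$ of $P$ is a zero of $\bar P$. If $P$ and $\bar P$ are not proportional, there are at most $(\deg P)^2$ such zeros.

Let $G_0$ be the product of the distinct remaining factors. Each of them has $\deg_xP=\deg_yP$. It also has $\partial_xP\ne0$, since otherwise both partial derivatives would vanish and $P$ would be a $p$th power. So $P$ is separable over $k(y)$. Every root of $G$ over $k(y)$ has multiplicity divisible by $q_1$, and hence $P^{q_1}$ divides $G$. Thus $\deg G_0\le2\deg_xG_0\le2\deg_xG/q_1$.
\end{proof}

\begin{lemma}\label{lem:surface}
If a nonzero $F\in k[x,y,t]$ vanishes at $(\bar y_v,y_v,t_v)$ for all $v\in E$, then $\Lambda(E)\ll\deg F$.
\end{lemma}

\begin{proof}
We may assume that $F$ is irreducible, of degree $\delta\le q/200$. By \eqref{eq:basic} we may also assume that it is not a polynomial in $t$ alone. As an element of $k[\zeta,\omega,x,t]$ it is admissible, of bidegree $(\deg_yF,\delta)$. If it is not split, apply Proposition \ref{prop:hodge}.

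If it is split, Theorem \ref{thm:split}(i) holds with $q_1\gg q/\delta$. For each $t\in\F$ the polynomial $F(\cdot,\cdot,t)$ is nonzero. By Lemma \ref{lem:conj} and the Schwartz--Zippel lemma, it has at most $\delta^2+2q\delta/q_1\ll\delta^2$ zeros $(\bar y,y)$. So $|E|\ll q\delta^2$, and Corollary \ref{cor:simple} finishes the proof.
\end{proof}

\begin{proposition}\label{prop:decomp}
Let $S$ be irreducible with $n=d+\delta\le q/100$, and let $w\le\mu_S$ be an integer valued weight. Then $w=w'+w''$, where $w'$ is the indicator of a set that occupies at most $n$ times, $w''\ge0$, and
\[
\Lambda(w'')\ll\delta+\Big(\frac{n^2}{q^2}\sum_vw(v)\Big)^{1/3}.
\]
\end{proposition}

\begin{proof}
If $\delta=0$, take $w'=w$. If $S$ is admissible and not split, take $w''=w$. Now let $S$ be split. By Corollary \ref{cor:simple}, the points with $\mu_S\ge2$ contribute $O(\delta)$ to $\Lambda(w)$. The rest of $w$ is the indicator of a set $E$ on which $\mu_S=1$. If $S\in k[x,y,t]$, then $\Lambda(E)\ll\delta$ by Lemma \ref{lem:surface}, so assume otherwise.

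By \eqref{eq:top} there are at most $n$ times $t$ with $F_S(\cdot,\cdot,t)=0$. Let $w'$ be the indicator of the part of $E$ at these times. At each of the other times apply Lemma \ref{lem:conj} to $F_S(\cdot,\cdot,t)$. By \eqref{eq:top} and both parts of Theorem \ref{thm:split}, what remains of $E$ is a union $E_1\cup E_2$ with the following properties. First, $|E_1|\le q\delta^2$. Second, each time slice of $E_2$ lies on a plane curve of degree $O(\delta n^2/q^2)$.

Corollary \ref{cor:simple} gives $\Lambda(E_1)\ll\delta$. The curves that contain $E_2$ have total degree $\Sigma\ll\delta n^2/q$. Vanishing on all of them imposes at most $(D+1)\Sigma$ conditions on a polynomial in $x,y,t$ of degree at most $D$. So some nonzero polynomial of degree at most $(6\Sigma)^{1/2}$ vanishes on them. By Corollary \ref{cor:simple} and Lemma \ref{lem:surface},
\[
\Lambda(E_2)\ll\delta+\min\Big\{\frac{|E_2|}{q\delta},\Big(\frac{\delta n^2}{q}\Big)^{1/2}\Big\}\le\delta+\Big(\frac{n^2|E_2|}{q^2}\Big)^{1/3},
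\]
where we used $\min(a,b)\le a^{1/3}b^{2/3}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
By Lemma \ref{lem:level} it suffices to prove $\mathcal C(7/6)$. Take $\kappa=\nu^{1/3}/200$. If $A<6\kappa^{-3/2}$, then $A\ll\nu^{-1/2}$ and we are done. Otherwise apply Lemma \ref{lem:choose}, and decompose each $w_j$ by Proposition \ref{prop:decomp}. By \eqref{eq:mass},
\[
\sum_{j,v}w_j'(v)|u(v)|^2\le2\nu\sum_j(d_j+\delta_j)\le4\kappa\nu q\le\tfrac12\nu q .
\]
Hence, by H\"older's inequality in $j$,
\[
\nu q\ll\sum_j\Lambda(w_j'')\ll\frac q{A\kappa^{1/2}}+\kappa^{2/3}\Big(\frac{q^3}{A^2}\Big)^{1/3}.
\]
That is, $\nu\ll\nu^{-1/6}A^{-1}+\nu^{2/9}A^{-2/3}$. Whichever term is larger, we get $A\ll\nu^{-7/6}$.
\end{proof}

\begin{remark}
The set $E_2$ in Proposition \ref{prop:decomp} is the only source of loss relative to prime fields. Without it we could take $\kappa$ constant and would obtain every $s>2$.
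\end{remark}

\appendix
\setcounter{secnumdepth}{0}
\section{Appendix: The Structure of Split Polynomials}

Here we prove Theorem \ref{thm:split}. Near $\zeta=\infty$, a solution $g$ of $g^p-g=\phi$ is much smaller than $\phi$. On a small analytic disc this forces certain Taylor coefficients to be small, and we compare this with the product formula. We begin with two local lemmas. All absolute values are non-archimedean and trivial on $k$.

\begin{lemma}\label{lem:implicit}
Let $\Psi(\lambda,\tau)$ be a formal power series over a field, with $\Psi(0,0)=0$ and $b=\partial_\tau\Psi(0,0)\ne0$. Let $\tau=\sum_{m\ge1}c_m\lambda^m$ solve $\Psi=0$. Then $c_m$ is a universal integer polynomial, of degree at most $2m-1$, in the other coefficients of $\Psi/b$.
\end{lemma}

\begin{proof}
Write the equation as $\tau=\sum a_{ij}\lambda^i\tau^j$, summed over $2i+j\ge2$. Then $c_m$ is a sum of terms $a_{ij}c_{m_1}\cdots c_{m_j}$ with $i+\sum m_l=m$. By induction each has degree at most $1+2(m-i)-j\le2m-1$.
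\end{proof}

\begin{lemma}\label{lem:disc}
Let $\mathcal A$ be a $k$-algebra whose fraction field $K$ carries a nontrivial absolute value. Suppose that $\varphi\in\mathcal A$ equals $g^p-g$ with $g\in K$. Let $\iota:\mathcal A\to K[[\lambda]]$ be a $k$-algebra map such that each $\iota(a)$ has constant term $a$ and converges for $|\lambda|<R$. Write $\iota(\varphi)-\varphi=\sum\Phi_m\lambda^m$, and suppose that $|\Phi_m|R^m\le B$ for all $m$, where $B\ge1$. Then for every power $m\ge1$ of $p$,
\[
\Big|\sum_{p^j\le m}\Phi_{p^j}^{\,m/p^j}\Big|\le B^{1/p}R^{-m}.
\]
\end{lemma}

\begin{proof}
The map $\iota$ extends to $K$. Pass to a complete algebraically closed extension, and take $R'<R$ in its value group. The series that converge for $|\lambda|\le R'$ form a Tate algebra in one variable, which is a principal ideal domain. The series $\iota(g)$ lies in its fraction field and is integral over it, so it belongs to it.

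Put $G=\iota(g)-g$ and $\Phi=\iota(\varphi)-\varphi$. Since $G^p-G=\Phi$, the Gauss norm of $G$ at radius $R'$ is at most $B^{1/p}$. On the other hand $G=-(\Phi+\Phi^p+\Phi^{p^2}+\cdots)$ as a formal series. Take the coefficient of $\lambda^m$ and let $R'\to R$.
\end{proof}

For a function field $K$ in one variable over a field $k_0$, we normalize its places by $\log|a|_{\mathfrak p}=-\deg(\mathfrak p)\operatorname{ord}_{\mathfrak p}(a)$. The product formula then holds. The height $h(a)=\sum_{\mathfrak p}\log^+|a|_{\mathfrak p}$ equals $[K:k_0(a)]$ if $a$ is transcendental over $k_0$, and is zero otherwise.

\begin{proof}[Proof of Theorem \ref{thm:split}(i)]
We may assume that $\delta_x:=\deg_xS\ge1$. Then $S^\flat$ has degree at least $q\delta_x$ in $\omega$, so $\zeta$ and $t$ are algebraically independent in $K_S$. If $d=0$, then $x$ is algebraic over $k(t)$ and $\omega=x^{1/q}+\zeta t^{1/q}$. In that case $\phi$ is a polynomial of degree $q+1$ in $\zeta$ over $\overline{k(t)}$, and $S$ is not split. So $d\ge1$.

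Let $q_1$ and $q_2$ be the largest powers of $p$ such that $S$ is a polynomial in $x^{q_1}$, $\zeta_2=\zeta^{q_2}$, $\omega_2=\omega^{q_2}$ and $t$. Choose one of $\zeta_2,\omega_2$ for which the partial derivative $b$ of $S$ is nonzero, and call the other one $\eta$. Let $S_1$ and $S_t$ be the partial derivatives in $x^{q_1}$ and $t$. Thus $S_1\ne0$. By Lemma \ref{lem:flat}(i), those of $b,S_1,S_t$ that are nonzero polynomials are nonzero in $K_S$.

We first choose a place of $K_S$ over $k(t)$. The degrees of $S^\flat$ give $h(\zeta)\ge q\delta_x$ and $h(\omega)\le2q\delta_x$. B\'ezout's theorem in the $(\zeta,\omega)$-plane gives $h(x)\le qd$. Define
\[
\log M_{\mathfrak p}=d\log^+|\zeta|_{\mathfrak p}+d\log^+|\omega|_{\mathfrak p}+\delta_x\log^+|x|_{\mathfrak p}.
\]
Then $M_{\mathfrak p}$ bounds every Taylor coefficient of $S$ at the point $(\zeta,\omega,x,t)$, and $\sum\log M_{\mathfrak p}\le4d\,h(\zeta)$. Let $T$ run over the nonzero members of $\{b,S_1,S_t\}$. By the product formula, the nonnegative numbers $\log M_{\mathfrak p}+\sum_T\log(M_{\mathfrak p}/|T|_{\mathfrak p})$ have sum at most $16d\,h(\zeta)$. Hence there is a place with $|\zeta|>1$ at which
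\[
M_{\mathfrak p}\le N\quad\text{and}\quad|T|\ge N^{-1}\ \text{for all such }T,\qquad\text{where } N=|\zeta|^{16d}.
\]
Since $|x|\le N<|\zeta|^q$ and $\omega^q=x+\zeta^qt$, we have $|\omega|=|\zeta|$. Thus $|\eta|=|\zeta|^{q_2}$.

We apply Lemma \ref{lem:disc} to $\mathcal A=k[\zeta_2,\omega_2,t]/(S^\flat)\subseteq K_S$ and $\varphi=\phi^{q_2}=\phi(\zeta_2,\omega_2)$. The fraction field of $\mathcal A$ contains the solution $g^{q_2}$. To define $\iota$, add $\tau$ to the chosen variable and $\lambda$ to $x$, and adjust $t$ so that $x+\zeta^qt=\omega^q$ is preserved. The increment of $t$ is a series in $\lambda$ and $\tau^{q/q_2}$ with linear part $-\zeta^{-q}\lambda$, and its coefficients have absolute value at most $|\zeta|^{-q}$. Now solve $S=0$ for $\tau=\sum c_m\lambda^m$.

Lemma \ref{lem:implicit} gives $|c_m|\le N^{4m-2}$. It also shows that ignoring the increment of $t$ changes $c_m$ by at most $|\zeta|^{-q}N^{4m}$. Without that increment the solution is a series in $\lambda^{q_1}$. Therefore
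\begin{equation}\label{eq:coeff}
|c_m|\le|\zeta|^{-q}N^{4m}\quad(m<q_1),\qquad |c_{q_1}+S_1/b|\le|\zeta|^{-q}N^{4q_1}.
\end{equation}
We have $\iota(\varphi)-\varphi=\pm(\eta^q\tau-\eta\tau^q)$. So Lemma \ref{lem:disc} applies with $R=N^{-4}$ and $B=|\eta|^q$, and $\Phi_m=\pm\eta^qc_m$ for $m<q$.

Suppose that $q_2>1$. As $S$ is irreducible, $\partial_xS$ and $S_t$ are not both zero. Also $\partial_xS$ is either $0$ or $S_1$, and $N^2<|\zeta|^q$. So $c_1=-(\partial_xS-\zeta^{-q}S_t)/b$ satisfies $|c_1|\ge|\zeta|^{-q}N^{-2}$. Lemma \ref{lem:disc} with $m=1$ gives
\[
|\zeta|^{2q}\le|\eta|^{q(1-1/p)}\le|\zeta|^qN^6 .
\]
This means $q\le96d$, which is false.

So $q_2=1$ and $|\eta|=|\zeta|$. Suppose that $N^{4q_1+2}<|\zeta|^{q/2}$, and take $m=q_1$ in Lemma \ref{lem:disc}. By \eqref{eq:coeff}, the last term of the sum has absolute value at least $|\zeta|^qN^{-2}$, and the others have absolute value at most $N^{4q_1}$. The lemma then gives $|\zeta|^{q(1-1/p)}\le N^{4q_1+2}$, a contradiction. Hence $16d(4q_1+2)\ge q/2$, and $q_1\ge q/(192d)$.
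\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:split}(ii)]
We may assume that $\deg_xF_S\ge1$. Let $Q$ be the largest power of $p$ such that $S$ is a polynomial in $\theta=\zeta^Q$ and $x,y,t$. Put $q_0=q/Q$, and let $d'\le d/Q$ be the degree of $S$ in $\theta$. Then $q_0\ge100$. In these variables $S$ has degree at most $n$ in $t$, and its derivative $S_\theta$ is nonzero in $K_S$ by Lemma \ref{lem:flat}(i). In $K_S$ we have
\begin{equation}\label{eq:rel}
x=y^q+\theta^{q_0}(t^q-t),\qquad\phi=\theta^{q_0}y-\zeta x .
\end{equation}

Let $\mathcal A=k[\theta,y,t]/(S^\flat)$, with fraction field $K$. Put $\varphi=\theta^{q_0}y-\theta x^Q$. It differs from $\phi$ by $\zeta x-(\zeta x)^Q$, so $\varphi=g^p-g$ for some $g\in K_S$. Since $K_S/K$ is purely inseparable, $g\in K$.

In the variables $\theta,y,t$, the polynomial $S^\flat$ has positive degree in $t$. So $\theta$ and $y$ are algebraically independent, and we regard $K$ as a function field over $k(y)$. The degrees of $S^\flat$ give $h(\theta)\le2q\delta$ and $h(t)\le2q_0\delta$. B\'ezout's theorem for $S$ and \eqref{eq:rel}, on $\mathbb P^1\times\mathbb P^1$ with coordinates $(\theta,t)$, gives $h(x)\le q_0n+qd'\le2q_0n$. Thus $b=\theta^{1-d'}S_\theta$ satisfies
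\begin{equation}\label{eq:heightb}
h(b)\le d'h(\theta)+\delta h(x)+nh(t)\le6q_0n\delta .
\end{equation}

Let $\Pi$ be the set of places with $|\theta|>1$ and $|x|\le1$. We claim that $|b|\le|\theta|^{-q_0/4}$ at each of them. At such a place $|t|\le1$ by \eqref{eq:rel}. Replace $y$ by $y+\lambda$ and $\theta$ by $\theta(1+\tau)$, and adjust $t$ so that $x$ in \eqref{eq:rel} is unchanged. The increment of $t$ has integral coefficients and no constant or linear terms. So $\theta^{-d'}S$ becomes a series with integral coefficients, in which the coefficient of $\tau$ is $b$. Solving for $\tau$ by Lemma \ref{lem:implicit} gives $|c_m|\le|b|^{1-2m}$. Lemma \ref{lem:disc} applies with $R=|b|^2$ and $B=|\theta|^{q_0}$, and for $m=1$ it reads
\[
|\theta^{q_0}-\theta x^Qc_1|\le|\theta|^{q_0/p}|b|^{-2}.
\]
If $|b|>|\theta|^{-q_0/4}$, the left side equals $|\theta|^{q_0}$, while the right side is less than $|\theta|^{5q_0/6}$. This proves the claim.

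It remains to show that $\Pi$ is large. The sum $\sum_\Pi\log|\theta|_{\mathfrak p}$ counts, with multiplicity, the roots $t$ of $S^\flat$ in an algebraic closure of $k(y)((1/\theta))$ for which $|x|\le1$. By \eqref{eq:top}, at least $q/2$ values $t_0\in\F$ have $\deg_xF_S(\cdot,\cdot,t_0)=\deg_xF_S$. For each of them substitute $t=t_0+\theta^{-q_0}\rho$. Then $\theta^{-d'}S^\flat$ is a polynomial in $\rho$ with integral coefficients, and its reduction is $F_S(y^q-\rho,y,t_0)$. It therefore has $\deg_xF_S$ roots with $|\rho|\le1$, and these have $|x|\le1$. By the claim and the product formula,
\[
h(b)\ge\frac{q_0}4\sum_{\Pi}\log|\theta|_{\mathfrak p}\ge\frac{q_0q}8\deg_xF_S .
\]
Comparing this with \eqref{eq:heightb} completes the proof.
\end{proof}

\end{document}
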